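\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Proposition}{Proposition}
\newtheorem{Remark}{Remark}
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Corollary}[Proposition]{Corollary}
\newtheorem{Definition}[Proposition]{Definition}
\def\e{\epsilon}
\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\ZZ{\mathbb{Z}}
\def\R{\mathcal{R}}
\def\SS{\mathcal{S}}
\def\OO{\mathcal{O}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title[Change of the adiabatic invariant]{The exponentially small change of the adiabatic invariant of a nonlinear oscillator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the exponentially small change of the action of a slowly modulated analytic Hamiltonian system with one degree of freedom, when the nearest complex singularity is a simple crossing of a separatrix. The exponent is the one predicted by Slutskin and by Landau and Lifshitz; the prefactor is explicit and never vanishes. The method rests on a normal form for the return map in the complex domain. It also gives all harmonics in the initial phase, and shows that formal adiabatic invariants diverge factorially. The hypotheses are verified for a modulated pendulum at every amplitude for which it keeps librating.
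\end{abstract}

\maketitle

\section{Introduction and main results}

The action of a slowly modulated oscillator is the first term of a formal invariant, a series in the rate $\e$ of the modulation \cite{Kruskal}. For analytic systems suitable truncations are conserved up to exponentially small errors \cite{N84,RS}. For a class of linear equations, Costin, Dupaigne and Kruskal \cite{CDK} summed the series to an invariant which is exact in a region of regularity, and pointed to complex singularities as the source of exponentially small corrections. These corrections decide whether the invariant is exact globally. The basic quantity is the total change $I_+-I_-$ of the action under a modulation which dies out as $t\to\pm\infty$.

For the linear oscillator the asymptotics of $I_+-I_-$ is classical \cite{Dykhne,Meyer,Wasow}. The nonlinear problem was treated heuristically by Slutskin \cite{Slutskin} and in \cite[\S51]{LL}. Neishtadt \cite{N00} proved the corresponding upper bound, with an arbitrarily small loss in the exponent; see also \cite{Su} and \cite[\S6.4]{AKN}. A first order approximation was justified for a weakly coupled model in \cite{BCG}. To our knowledge, neither an asymptotic formula nor a lower bound has been proved for a general nonlinear oscillator. Here we prove such a formula. Neither the nonlinearity nor the amplitude of the modulation is assumed small.

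\centerline{*}

We consider
\begin{equation}\label{1}
\dot q=H_p(p,q,\tau),\qquad \dot p=-H_q(p,q,\tau),\qquad \tau=\e t\qquad(\e\to0^+),
\end{equation}
with $H$ holomorphic on an open set and real for real arguments. The point $z=(p,q)$ lies in $\CC^2$, or in a smooth quotient of an open part of $\CC^2$ by a group preserving $p\,dq$. The main example is the {\em pendulum with slowly varying parameter}
\begin{equation}\label{pend}
\ddot q+g(\e t)\sin q=0 .
\end{equation}

The {\em frozen} system is \eqref{1} with $\tau$ held fixed. Suppose that for real $\tau$ it has a family of periodic orbits, called {\em cycles}, with action-angle variables $z=z(I,\phi,\tau)$ and frequency $\omega(I,\tau)>0$. Thus $2\pi I=\oint p\,dq$, and \eqref{1} becomes
\begin{equation}\label{aa}
\dot I=-\e\,\partial_\phi H_1,\qquad \dot\phi=\omega+\e\,\partial_IH_1,
\end{equation}
where $H_1$ is $2\pi$-periodic in $\phi$ and
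$$\partial_IH_1=p_\tau q_I-p_Iq_\tau,\qquad \partial_\phi H_1=p_\tau q_\phi-p_\phi q_\tau .$$
Writing $\langle\cdot\rangle$ for the mean in $\phi$, we put
$$\zeta(I,\tau)=\int_0^\tau\omega(I,\tau')\,d\tau',\qquad
\beta(I,\tau)=\int_0^\tau\langle\partial_IH_1\rangle(I,\tau')\,d\tau' .$$
The second integral is Hannay's angle \cite{Hannay}. The asymptotic actions and phases of a solution are defined by
\begin{equation}\label{data}
I(t)\to I_\pm,\qquad \phi(t)-\e^{-1}\zeta(I_\pm,\tau)-\beta(I_\pm,\tau)\to\varphi_\pm\qquad(t\to\pm\infty).
\end{equation}

\centerline{*}

Fix an action $I_0$ and continue the cycles $I=I_0$ to complex $\tau$. This means that the action-angle variables continue holomorphically near $I=I_0$, $\phi\in\RR$, with $\omega\ne0$ and with $(z,\tau)$ in the domain of $H$. The simplest way for a cycle to degenerate is to be pinched by a critical point of $H$.

To describe this, let $z_*$ be a nondegenerate critical point of $H(\cdot,\tau_*)$, with eigenvalues $\pm\lambda$. Let $z_0(t)$, $\lambda t\in\RR$, be a nonconstant frozen solution tending to $z_*$ at both ends, with $H$ holomorphic near the closure of this loop. The critical point and the loop persist for $\tau$ near $\tau_*$. Denote their energy by $E_*(\tau)$, the eigenvalue by $\lambda(\tau)$, and the integral $\oint p\,dq$ over the loop by $S(\tau)$.

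Let $\Sigma$ be a holomorphic surface in $(z,\tau)$ space through $(z_0(0),\tau_*)$, transversal to the frozen flow. The energy $E$ and $\tau$ are coordinates on $\Sigma$. For $E-E_*(\tau)$ small and nonzero, each determination of its logarithm gives a periodic orbit which starts on $\Sigma$, follows the loop once, and has period
$$T=-\lambda(\tau)^{-1}\log(E-E_*(\tau))+O(1)$$
(see \S\ref{sec:near}).

\begin{Definition}\label{D1}
The cycles $I=I_0$ reach a simple crossing at $\tau_*$ if
\begin{enumerate}
\item as $\tau\to\tau_*$ they are these periodic orbits, with $E-E_*(\tau)\to0$ and $\arg(E-E_*(\tau))$ bounded;
\item for $\tau$ near $\tau_*$ and $I$ near $I_0$ the origin $\phi=0$ is taken on $\Sigma$;
\item the number
\begin{equation}\label{Theta}
\Theta=-S'(\tau_*)/\lambda
\end{equation}
is not zero.
\end{enumerate}
\end{Definition}

Note that then $S(\tau_*)=2\pi I_0$. We use $s=\zeta(I_0,\tau)$ as a coordinate in place of $\tau$. Given $\zeta_*$ with $\gamma=\Im\zeta_*>0$, let $\SS$ be the strip $|\Im s|\le\gamma$ with $\zeta_*$ and $\bar\zeta_*$ removed. Let $\SS_r$ consist of the points of $\SS$ at distance at least $r$ from both. The following hypothesis says that the nearest singularity is a simple crossing.

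\medskip\noindent
{\bf (A)} For every small $r>0$ there is $\delta>0$ such that $\tau(s)$ and the action-angle variables continue holomorphically to
$$|I-I_0|<\delta,\qquad|\Im\phi|<\delta,\qquad \dist(s,\SS_r)<\delta(1+|s|).$$
In this region $\omega$ and $1/\omega$ are bounded and $H_1=O((1+|s|)^{-4})$. As $s\to\zeta_*$ in $\SS$, the cycles $I=I_0$ reach a simple crossing $\tau_*$.
\medskip

We write $L=\log(1/\e)$ throughout.

\begin{Theorem}\label{T1}
Assume {\rm(A)}. Then $\beta(I_0,\tau)$ has a limit $\beta_*$ as $s\to\zeta_*$. For small $\e$ and real $\varphi$, equation \eqref{1} has exactly one solution with $I_-=I_0$ and $\varphi_-=\varphi$. Uniformly in $\varphi$,
\begin{equation}\label{main}
I_+-I_-=\frac{\e}{\pi}\,\Re\Big(\Theta\,e^{i(\varphi+\zeta_*/\e+\beta_*)}\Big)+O\big(\e^2L^4e^{-\gamma/\e}\big).
\end{equation}
\end{Theorem}

In particular, the largest change of the action is asymptotic to
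$$\pi^{-1}|\Theta|\,e^{-\Im\beta_*}\,\e\, e^{-\gamma/\e},$$
and no first integral of \eqref{1} reduces to the action at both $t=-\infty$ and $t=+\infty$.

Formula \eqref{main} is the first harmonic of a nonlinear Stokes transition, which we find in full. Let $\zeta_*'$ be the derivative with respect to $I_0$ of the singular value $\zeta_*$, and put
$$X=e^{i(\varphi+\zeta_*/\e+\beta_*)},\qquad Y=\gamma/\e+\Im\beta_*-10\pi .$$

\begin{Theorem}\label{T2}
Assume {\rm(A)}. Then $I_+$ and $\varphi_+-\varphi$ extend to $2\pi$-periodic holomorphic functions of $\varphi$ in $|\Im\varphi|\le Y$. For $-Y\le\Im\varphi\le0$,
\begin{equation}\label{stokes}
\begin{aligned}
I_+-I_0&=\frac{\e\Theta}{2\pi}\log(1+X)+O(\e^2L^4),\\
\varphi_+-\varphi&=-\frac{\zeta_*'\Theta}{2\pi}\log(1+X)+O(\e L^4).
\end{aligned}
\end{equation}
For each fixed $k\ge1$, the coefficient of $e^{ik\varphi}$ in $I_+$ is
\begin{equation}\label{ck}
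c_k=\frac{(-1)^{k-1}}{k}\,\frac{\e\Theta}{2\pi}\,e^{ik(\zeta_*/\e+\beta_*)}\big(1+O(\e L^4)\big).
\end{equation}
\end{Theorem}

The next result does not need (A), and so applies to periodic modulations too. A {\em formal invariant} is a series $\sum\e^n\mathcal I_n(I,\phi,\tau)$ with $\mathcal I_0=I$, periodic in $\phi$, whose derivative along \eqref{aa} vanishes to all orders.

\begin{Theorem}\label{T3}
Suppose that the cycles $I=I_0$ can be continued along some path from a real point $\tau_0$ to a simple crossing. Let $U$ be any complex neighbourhood of the cycle $I=I_0$, $\tau=\tau_0$. Then every formal invariant with coefficients holomorphic in $U$ satisfies
$$\limsup_{n\to\infty}\Big(\frac1{n!}\sup_U|\mathcal I_n|\Big)^{1/n}>0 .$$
\end{Theorem}

For the librations of \eqref{pend} we take $\phi=0$ at $q=0$, $\dot q>0$. The separatrix has action $I_0$ when $g$ equals $g_*=(\pi I_0/8)^2$.

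\begin{Corollary}\label{C}
{\rm(a)} Let $g=1-\kappa\sech^2\tau$, with $0<\kappa<1$ and $0<g_*<1-\kappa$. Define $\eta\in(0,\pi/2)$ and $\gamma_0>0$ by
$$\cos^2\eta=\frac{\kappa}{1-g_*},\qquad \gamma_0=\int_0^\eta\omega(I_0,iy)\,dy .$$
Then
$$I_+-I_-=\frac{16(1-g_*)\tan\eta}{\pi g_*}\,\e\,e^{-2\gamma_0/\e}\big(\sin2\varphi+O(\e L^4)\big).$$

{\rm(b)} Let $g$ be a nonconstant real polynomial or trigonometric polynomial. If $g(\tau_0)>g_*>0$ and $g_*$ is not a critical value of $g$, the conclusion of Theorem \ref{T3} holds.
\end{Corollary}

\begin{Remark}
The constant $\Theta$ is computed from the frozen system alone. In many exponentially small problems the prefactor is instead a Stokes constant known only numerically; see for example \cite{Gelfreich}. The factor $e^{-\Im\beta_*}$ is the analogue of the geometric prefactor in two-level quantum systems \cite{Berry,JKP}. For divergence of adiabatic series in linear problems without a transition, see \cite{Bha}.
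\end{Remark}

\begin{Remark}
Two ideas in the proof are borrowed. Summing the contributions of successive passages near a saddle is the method of Timofeev \cite{Timofeev}, Neishtadt \cite{N86}, and Cary, Escande and Tennyson \cite{CET} for real separatrix crossings. Reading off an exponentially small quantity as a Fourier coefficient at the edge of a complex strip is Lazutkin's method; see \cite{Gelfreich}. For the heuristic prediction the priority is Slutskin's.
\end{Remark}

\section{Proof of Theorems \ref{T1} and \ref{T2}}

We follow solutions by their returns to the surface $\phi=0$. For complex $\varphi$ these returns lie near a horizontal line in the $s$ plane. We raise the line to within $O(\e)$ of $\zeta_*$, where the change of the action is of order $\e$ and can be computed. Constants $C,c>0$ do not depend on $\e$ and may change from line to line.

\subsection{Formal derivation}
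Near the loop put $J=(E-E_*)/\lambda$, so that
$$2\pi I\approx S(\tau)+J-J\log J .$$
One turn adds $\e\Theta$ to $J$. It lasts about $-\lambda^{-1}\log J$, and therefore adds $\e\Theta\log J$ to $S$. The total change of $2\pi I$ is thus the error of the midpoint rule for $\int\log J\,dJ$. If the successive values of $J$ are $\e\Theta(\xi+n)$, this error is $\e\Theta\sum_n\rho(\xi+n)$, where
$$\rho(\xi)=-\int_{-1/2}^{1/2}\log(1+x/\xi)\,dx .$$

We shall use the following exact facts. For $|\xi|\ge1$ we have $\rho=O(\xi^{-2})$ and $\rho'=O(\xi^{-3})$. Moreover
\begin{equation}\label{sum}
\sum_{n\in\ZZ}\rho(\xi+n)=\log\big(1-e^{-2\pi i\xi}\big)\qquad(\Im\xi<0).
\end{equation}
Indeed, $\rho'(\xi)=\xi^{-1}-\log(\xi+\frac12)+\log(\xi-\frac12)$, so both sides have derivative $\pi\cot\pi\xi-i\pi$. Both tend to $0$ as $\Im\xi\to-\infty$.

\subsection{The return map away from the crossing}\label{sec:far}
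Take $\phi$ as the independent variable in \eqref{aa} and let it run over the real interval $[0,2\pi]$. This defines the return map $\R$ of the surface $\phi=0$. It is holomorphic in $(I,s,\e)$ and is the identity for $\e=0$. Put
$$u=\frac{H_1-\langle H_1\rangle}{\omega},\qquad \hat I=I+\e u,\qquad \hat\zeta=\zeta(\hat I,\tau)+\e\beta(\hat I,\tau).$$
Let $P$ and $Q$ be the restrictions of $\hat I$ and $\hat\zeta$ to $\phi=0$.

\begin{Lemma}\label{L1}
Assume {\rm(A)} and fix a small $r$. For some $\delta'>0$ and all small $\e$, the functions $(P,Q)$ are coordinates on a region given by
$$|P-I_0|<\delta',\qquad \dist(Q,\SS_r)<\delta'(1+|Q|).$$
In this region
$$\R(P,Q)=(P,Q+2\pi\e)+\mathbf e(P,Q),$$
where $\mathbf e$ and its first derivatives are $O(\e^3(1+|Q|)^{-3})$.
\end{Lemma}

\begin{proof}
We have $P=I+O(\e(1+|s|)^{-4})$ and $Q=s+O(|I-I_0|(1+|s|)+\e)$. By Cauchy's estimates we can solve for $(I,s)$ by contraction in the polydisc $|I-P|\le c$, $|s-Q|\le c(1+|Q|)$.

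Since $H_1=\omega u+\langle H_1\rangle$, equations \eqref{aa} give
\begin{equation}\label{avg}
\begin{aligned}
\frac{d\hat I}{dt}&=\e^2\big[u_\phi(\omega_Iu+\langle H_1\rangle_I)+u_\tau\big],\\
\frac{d}{dt}(\hat\zeta-\e\phi)&=-\e^2\omega u_I+\zeta_I\frac{d\hat I}{dt}+O\big(\e^3(1+|s|)^{-4}\big).
\end{aligned}
\end{equation}
The terms of order $\e^2$ have mean zero in $\phi$. They are $O(\e^2(1+|s|)^{-3})$, as are their derivatives, because $\zeta_I=O(1+|s|)$. During one turn $I$ and $s$ vary by $O(\e)$, and $dt=(1+O(\e))\,d\phi/\omega$. Integration over the turn gives the bound on $\mathbf e$. Cauchy's estimates give the bound on its derivatives.
\end{proof}

Let $Q_n^0=2\pi\e n-\e\varphi$, with $\varphi$ complex. Suppose that these points are within $O(\e)$ of $\SS_r$ for $n\le n_0$. The equation
$$w_n=(I_0,Q_n^0)+\sum_{j<n}\mathbf e(w_j),\qquad n\le n_0,$$
is then a contraction in the supremum norm, with constant $O(\e^2)$. It defines an incoming orbit $w_n=(P_n,Q_n)$ of $\R$, holomorphic in $\varphi$, with
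\begin{equation}\label{in}
w_n=(I_0,Q_n^0)+O(\e^2),\qquad w_n(\varphi+2\pi)=w_{n-1}(\varphi).
\end{equation}

Next take a point with $P=I_0+O(\e)$, such that the half line $Q+\RR^+$ stays within $O(\e)$ of $\SS_r$. By Lemma \ref{L1} its forward orbit stays in the chart. Along this orbit $P_n$ and $Q_n-2\pi\e n$ vary by $O(\e^2)$, and they have limits which are holomorphic in the starting point.

For a real solution, let $w_n$ be the point where $\phi=2\pi n$. We have $P_n-I_\pm=O(Q_n^{-2})$ and $\zeta_I=O(Q_n)$ as $n\to\pm\infty$. Together with \eqref{avg}, this shows that \eqref{data} is equivalent to
\begin{equation}\label{data2}
P_n\to I_\pm,\qquad 2\pi n-Q_n/\e\to\varphi_\pm\qquad(n\to\pm\infty).
\end{equation}
This proves the existence and uniqueness claimed in Theorem \ref{T1}. For complex $\varphi$ we use \eqref{data2} to continue $I_+$ and $\varphi_+$.

\subsection{The return map near the crossing}\label{sec:near}
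This subsection and the next use only Definition \ref{D1}. The argument of the variable $J$ below is always kept bounded.

\begin{Lemma}\label{L2}
Near $(z_0(0),\tau_*)$ the surface $\Sigma$ has holomorphic coordinates $(J,G)$, depending holomorphically on $\e$, with the following properties. Put
$$\ell(J)=\log(J/J_*),\qquad F(J)=J-J\ell(J),$$
where $J_*\ne0$ is a suitable constant, so that $F'=-\ell$.
\begin{enumerate}
\item For $\e=0$, $J$ is a nonvanishing holomorphic multiple of $E-E_*(\tau)$, and the periodic orbits near the loop have $\oint p\,dq=G+F(J)$.
\item There is a holomorphic function $\vartheta(J,G,\e)$, with $\vartheta(0,2\pi I_0,0)=\Theta$, such that for $|J|\ge2|\Theta|\e$ the return map is
\begin{equation}\label{split}
\R=\Phi_G^{\e/2}\circ\Phi_F^{\e}\circ\Phi_G^{\e/2}+O(\e^3L).
\end{equation}
Here $\Phi_G^t$ is the flow of $\dot J=\vartheta$, $\dot G=0$, and $\Phi_F^t$ is the flow of $\dot J=0$, $\dot G=\vartheta\,\ell(J)$.
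\end{enumerate}
\end{Lemma}

\begin{proof}
{\em Normal form at the saddle.} By Moser's theorem \cite{Moser} (see also \cite{Vey}) there are holomorphic canonical coordinates $(x,y)$ near $z_*$, depending holomorphically on $\tau$, in which
$$H=N_0(J,\tau)=E_*(\tau)+\lambda(\tau)J+O(J^2),\qquad J=xy .$$
Here $x$ is the momentum. The dependence of the coordinates on $\tau$ adds a holomorphic term of order $\e$ to the Hamiltonian.

If $f$ is holomorphic in a polydisc and contains no monomials $x^jy^j$, the equation
$$\partial_JN_0\,(y\partial_y-x\partial_x)\chi=f$$
has a holomorphic solution there. So two averaging steps, holomorphic in $\e$, reduce the Hamiltonian to
$$N(J,\tau,\e)+\e^3N_3(x,y,\tau,\e),\qquad N=N_0+O(\e).$$
Put $\sigma=\int_{\tau_*}^\tau N_J(J,\tau',\e)\,d\tau'$.

For $\e=0$ the loop enters the polydisc along $y=0$ and leaves along $x=0$. Choose points $(x_0,0)$ and $(0,y_0)$ on it, close to the origin. On the surfaces $\Sigma_{\rm in}=\{x=x_0\}$ and $\Sigma_{\rm out}=\{y=y_0\}$ use the coordinates $(J,\sigma)$. Let $J_*=x_0y_0$.

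{\em Passage near the saddle.} Start on $\Sigma_{\rm in}$ with $J$ small and $|J|\ge c\e$. Take $\log y$ as the independent variable, along the segment from $\log(J/x_0)$ to $\log y_0$. This segment has length $O(L)$, and $|y|\ge c\e$ on it. The equations are
$$\dot J=O(\e^3),\qquad \dot\sigma=\e N_J+O(\e^3),\qquad \frac{d\log y}{dt}=N_J+O(\e^3/y).$$
Hence
$$\frac{dJ}{d\log y}=O(\e^3),\qquad \frac{d\sigma}{d\log y}=\e+O(\e^3),$$
and the solution stays in the polydisc. The resulting map from $\Sigma_{\rm in}$ to $\Sigma_{\rm out}$ is
\begin{equation}\label{loc}
\Gamma_0(J,\sigma)=(J,\sigma-\e\ell(J))+O(\e^3L).
\end{equation}
For a function $f(J,\sigma)$, let $\Phi_f^t$ denote the flow of $\dot\sigma=f_J$, $\dot J=-f_\sigma$. Then the main term of \eqref{loc} is $\Phi_F^\e$.

{\em Passage along the loop.} The flow along the compact part of the loop gives maps $\Gamma_-:\Sigma_{\rm out}\to\Sigma$ and $\Gamma_+:\Sigma\to\Sigma_{\rm in}$. They are holomorphic in all variables, including $\e$. For $\e=0$ they preserve $E$ and $\tau$, so $\Gamma=\Gamma_+\circ\Gamma_-$ is then the identity in $(J,\sigma)$.

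The form $dH\wedge d\tau-\e\,dp\wedge dq$ is preserved by maps between transversals along the flow. On both $\Sigma_{\rm in}$ and $\Sigma_{\rm out}$ it equals $dJ\wedge d\sigma+O(\e^3)$. Write $\Gamma=\exp(\e V_0+\e^2V_1)+O(\e^3)$. Comparing powers of $\e$, we see that both vector fields $V_0$ and $V_1$ preserve $dJ\wedge d\sigma$. Thus
$$\Gamma=\Phi_G^\e+O(\e^3),\qquad G=G^0+\e G^1,$$
with $G^0$ and $G^1$ holomorphic near $(0,0)$.

{\em The return map.} We have $\R=\Gamma_-\circ\Gamma_0\circ\Gamma_+$. For $\e=0$ and $J\ne0$ the same three passages close up, giving the periodic orbits described before Definition \ref{D1}.

For small $J$, the broken path in the $t$ plane used here can be deformed to the segment $[0,T]$. Indeed the segment is nearly parallel to $\lambda^{-1}\RR$, and inside the polydisc the frozen motion is holomorphic in a full strip of the $t$ plane. So $\R$ agrees with the map of \S\ref{sec:far} wherever the cycles are these orbits. For fixed $J\neq0$ it is holomorphic in $\e$.

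Use $\Phi_G^{-\e/2}\circ\Gamma_+$ as coordinates $(J,\sigma)$ on $\Sigma$. In these coordinates $\R=\Phi_G^{-\e/2}\circ\Gamma\circ\Gamma_0\circ\Phi_G^{\e/2}$, which is \eqref{split}.

It remains to identify $G^0$. By \eqref{split}, the first order term of $\R$ is the Hamiltonian field of $G^0+F$ for the form $dJ\wedge d\sigma$. At $\e=0$ this form equals $dE\wedge d\tau$. On the other hand, to first order one turn changes $\tau$ by $\e T$ and $E$ by $\e\oint H_\tau\,dt$. The function $\mathcal A(E,\tau)=\oint p\,dq$ satisfies
$$\mathcal A_E=T,\qquad \mathcal A_\tau=-\oint H_\tau\,dt .$$
So $\mathcal A$ has the same Hamiltonian field, and $\mathcal A=G^0+F$ after a constant is added to $G^0$.

Letting $J\to0$ gives $G^0=S(\tau)$ on $J=0$. Therefore $\vartheta:=-G_\sigma$ equals $-S'(\tau_*)/\lambda=\Theta$ at the origin. As $\Theta\ne0$, we may replace the coordinate $\sigma$ by $G$. The two flows then take the stated form.
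\end{proof}

\subsection{Passing the crossing}\label{sec:pass}
We suppress the argument $\e$ of $\vartheta$ and define
$$K=G+F(J),\qquad Z=\int_0^J\frac{dj}{\vartheta(j,K-F(j))},$$
integrating along the segment. As a function of $(J,K)$, $Z$ satisfies
\begin{equation}\label{Z}
\partial_JZ=\frac1\vartheta,\qquad \partial_KZ=O(J),\qquad Z=\frac{J}{\vartheta(J,G)}+O(J^2\ell).
\end{equation}
Shrink the neighbourhood so that $\vartheta/\Theta$ is close to $1$, and fix a determination of $\ell$. For small $r$ and $\delta_1$, the functions $(K,Z)$ are then coordinates on a region
$$\mathcal D:\qquad |K-2\pi I_0|<\delta_1,\qquad 0<|Z|<5r,\qquad |\arg Z+\pi/2|<3\pi/4 .$$
In $\mathcal D$ the ratio $J/(\Theta Z)$ is close to $1$. From now on $r$ is fixed. We write $\Delta f=f\circ\R-f$.

\begin{Lemma}\label{L3}
At points of $\mathcal D$ with $|Z|\ge3\e$,
\begin{align}
\Delta K&=\e\Theta\,\rho\Big(\frac Z\e+\frac12\Big)+O\Big(\frac{\e^3L^3}{|Z|}+\frac{\e^3|K-2\pi I_0|}{|Z|^2}\Big),\label{dK}\\
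\Delta Z&=\e+O\Big(\frac{\e^3L^3}{|Z|}\Big).\label{dZ}
\end{align}
\end{Lemma}

\begin{proof}
The remainder in \eqref{split} changes $K$ and $Z$ by $O(\e^3L^2)$, so we may drop it. Write the three stages as
$$(J_0,G_0)\to(J_1,G_0)\to(J_1,G_1)\to(J_2,G_1).$$
All values $j$ on the segments $[J_0,J_1]$ and $[J_1,J_2]$ have modulus comparable to $|Z|$. Put
$$\ell_1=\ell(J_1),\qquad\theta_0=\vartheta(J_1,G_0),\qquad\theta_1=\vartheta(J_1,G_1).$$
Then $\ell_1=O(L)$ and $\theta_1-\theta_0=O(\e L)$.

The trapezoidal rule for the middle stage gives
$$G_1-G_0=\tfrac\e2(\theta_0+\theta_1)\ell_1+O(\e^3L^3).$$
Taylor's formula for the two outer stages gives
\begin{align*}
J_1-J_0&=\tfrac\e2\theta_0-\tfrac{\e^2}8(\vartheta\vartheta_J)(J_1,G_0)+O(\e^3),\\
J_2-J_1&=\tfrac\e2\theta_1+\tfrac{\e^2}8(\vartheta\vartheta_J)(J_1,G_1)+O(\e^3).
\end{align*}
Hence $G_1-G_0=(J_2-J_0)\ell_1+O(\e^3L^3)$. Since $F'=-\ell$, we get
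$$\Delta K=-\int_{J_0}^{J_2}\log(j/J_1)\,dj+O(\e^3L^3).$$
The endpoints are $J_1\mp\e\theta_0/2+O(\e^2L)$, and the integrand is $O(\e/|Z|)$. So
$$\Delta K=\e\theta_0\,\rho\Big(\frac{J_1}{\e\theta_0}\Big)+O\Big(\frac{\e^3L^3}{|Z|}\Big).$$
Now $\theta_0=\Theta+O(|Z\log Z|+|K-2\pi I_0|)$. By \eqref{Z}, $J_1/\theta_0=Z+\e/2+O(Z^2\log Z)$. The bounds on $\rho$ and $\rho'$ then give \eqref{dK}. In particular $\Delta K=O(\e^2/|Z|)$.

To prove \eqref{dZ}, put $v=1/\vartheta$ and let $K$ be the initial value. By \eqref{Z} and \eqref{dK},
$$\Delta Z=\int_{J_0}^{J_2}v(j,K-F(j))\,dj+O(\e^3L^3/|Z|).$$
The definition of $\Phi_G$ gives
$$\e=\int_{J_0}^{J_1}v(j,G_0)\,dj+\int_{J_1}^{J_2}v(j,G_1)\,dj .$$
Up to errors $O(\e^2/|Z|)$, we have $K-F(j)=G_0+(j-J_0)\ell_1$ on the first segment and $K-F(j)=G_1+(j-J_2)\ell_1$ on the second. Subtracting the last two displays,
$$\Delta Z-\e=\tfrac12v_G(J_1,G_0)\,\ell_1\big[(J_1-J_0)^2-(J_2-J_1)^2\big]+O(\e^3L^3/|Z|).$$
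The bracket is $O(\e^3L)$, which proves \eqref{dZ}.
\end{proof}

\begin{Lemma}\label{L4}
Let an orbit of $\R$ start at $(K_0,Z_0)$, where
$$K_0=2\pi I_0+O(\e),\qquad -3r\le\Re Z_0\le-r,\qquad -r\le\Im Z_0\le-4\e .$$
Let the integer $M$ satisfy $r\le\Re Z_0+M\e\le3r$. Then the orbit stays in $\mathcal D$ for $0\le n\le M$, with $K_n=K_0+O(\e)$, and
\begin{align*}
Z_n&=Z_0+n\e+O(\e^2L^4),\\
K_M&=K_0+\e\Theta\log\big(1+e^{-2\pi iZ_0/\e}\big)+O(\e^2L^4).
\end{align*}
\end{Lemma}

\begin{proof}
Suppose that the points with index $j<n$ lie in $\mathcal D$ and satisfy $|Z_j-Z_0-j\e|\le\e$. Then $\Im Z_j\le-3\e$, and
$$\sum_{j<n}|Z_j|^{-1}\le CL/\e,\qquad \sum_{j<n}|Z_j|^{-2}\le C/\e^2 .$$
By Lemma \ref{L3}, $Z_n-Z_0-n\e=O(\e^2L^4)$ and $K_n-K_0=O(\e)$. This closes the induction.

Now add the relations \eqref{dK}. Their remainders sum to $O(\e^2L^4)$. Put $\xi=Z_0/\e+\frac12$. Replacing $Z_n/\e+\frac12$ by $\xi+n$ costs
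$$O(\e^2L^4)\sum_n|\xi+n|^{-3}=O(\e^2L^4).$$
Extending the sum to all $n\in\ZZ$ costs $O(\e^2)$, since the added terms have $|\xi+n|\ge r/(2\e)$. Finally apply \eqref{sum}.
\end{proof}

\subsection{Matching the two descriptions}\label{sec:match}
Let $\OO$ be a thin connected neighbourhood, in the coordinates $(K,Z)$, of the half annulus
\begin{equation}\label{half}
K=2\pi I_0,\qquad r/2\le|Z|\le4r,\qquad \Im Z\le0 .
\end{equation}
We take $\OO$ to be a product. By Lemma \ref{L3}, $\R(K,Z)=(K,Z+\e)+O(\e^3L^3)$ on $\OO$.

Let $f=f_0+\e f_1+\cdots$ be holomorphic in $(K,Z,\e)$ on $\OO$, and suppose that $\Delta f=O(\e^3L^3)$. The terms of order $\e$ and $\e^2$ give $\partial_Zf_0=\partial_Zf_1=0$. Hence
\begin{equation}\label{M}
f=f_0(K)+\e f_1(K)+O(\e^2).
\end{equation}

\begin{Lemma}\label{L5}
Assume {\rm(A)}. For a suitable determination of $\ell$, the region $\OO$ lies in the chart of Lemma \ref{L1}, and on it
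\begin{equation}\label{match}
P=\frac K{2\pi}+\e a(K)+O(\e^2),\qquad Q=2\pi Z+\zeta_*(P)+\e b(P)+O(\e^2).
\end{equation}
The functions $a$, $b$, $\zeta_*(\cdot)$ are holomorphic and $\zeta_*(I_0)=\zeta_*$. The limit $\beta_*$ exists and equals $b(I_0)$.
\end{Lemma}

\begin{proof}
For $\e=0$ we have $K=2\pi I$ by Lemma \ref{L2}. On the curve $I=I_0$, the first order term of $\R$ moves $s$ with speed $\omega T=2\pi$ and $Z$ with speed $1$. Since $Z\to0$ as $s\to\zeta_*$, it follows that
$$2\pi Z=s-\zeta_* .$$
So the part of $\SS$ near $\zeta_*$ is a lower half disc in $Z$, and the cycles select a determination of $\ell$ on it. For small $r$ the half annulus \eqref{half} lies over $\SS_r$. This proves the first assertion.

By Lemmas \ref{L1} and \ref{L3}, we may apply \eqref{M} to $P$ and to $Q-2\pi Z$. Expressing $K$ through $P$ in the second result gives \eqref{match}. At $\e=0$ it says that $\zeta_*(I)$ is the limit of $\zeta(I,\tau)$ as $Z\to0$. Thus $\zeta_*(I)$ is the singular value belonging to the action $I$, and $\zeta_*(I_0)=\zeta_*$.

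The same argument applies with any smaller inner radius in \eqref{half}, for a thinner $\OO$. By connectedness it gives the same functions. Let $K_\e$ be the solution near $2\pi I_0$ of
$$K_\e/2\pi+\e a(K_\e)=I_0 .$$
For fixed $J$, consider the point with $G=K_\e-F(J)$. There $P=I_0+O(\e^2)$, so
$$\zeta(I_0,\tau)+\e\beta(I_0,\tau)=2\pi Z+\zeta_*+\e b(I_0)+O(\e^2).$$
Differentiating at $\e=0$ gives
$$\omega(I_0,\tau)\,\partial_\e\tau+\beta(I_0,\tau)=2\pi\,\partial_\e Z+b(I_0).$$
Now let $J\to0$. The derivative $\partial_\e\tau$ stays bounded, because $\tau$ is holomorphic in $(J,G,\e)$. Also $\partial_\e Z=O(J)$ and $\omega=2\pi/T\to0$. Hence $\beta(I_0,\tau)\to b(I_0)$.
\end{proof}

\subsection{Return to the real solutions}\label{sec:end}
By reflection in the real axis it suffices to consider $-Y\le\Im\varphi\le0$. The points $Q_n^0$ then lie on a line at the distance $d=\gamma+\e\Im\varphi$ below $\zeta_*$.

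If $d\ge4r$, the whole orbit stays in the chart of Lemma \ref{L1}. Then $I_+-I_0=O(\e^2)$ and $\varphi_+-\varphi=O(\e)$. Since $X$ is exponentially small, \eqref{stokes} holds. This case includes a neighbourhood of the real axis.

If $d\le6r$, follow the incoming orbit to an index $n_0$ at which $\Re Z=-2r+O(\e)$. By \eqref{in} and \eqref{match}, at this point
$$K=2\pi I_0+O(\e),\qquad 2\pi Z=2\pi\e n_0-\e\varphi-\zeta_*-\e\beta_*+O(\e^2).$$
The choice of $Y$ ensures that $-r\le\Im Z\le-4\e$, and $e^{-2\pi iZ/\e}=X(1+O(\e))$.

Lemma \ref{L4} carries the orbit to an index $n_1$ at which $\Re Z=2r+O(\e)$. There it is again in $\OO$, and \eqref{match} gives
\begin{equation}\label{jump}
\begin{aligned}
P_{n_1}-P_{n_0}&=\frac{\e\Theta}{2\pi}\log(1+X)+O(\e^2L^4),\\
Q_{n_1}-Q_{n_0}&=2\pi\e(n_1-n_0)+\zeta_*'\,(P_{n_1}-P_{n_0})+O(\e^2L^4).
\end{aligned}
\end{equation}
After $n_1$ the orbit stays in the chart of Lemma \ref{L1}, and \eqref{data2} yields \eqref{stokes}.

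Locally in $\varphi$ the indices $n_0,n_1$ can be kept fixed, so the construction is holomorphic. It does not depend on their choice, since both charts describe the same map $\R$ on $\OO$. For $4r\le d\le6r$ the orbit stays in $\OO$ between $n_0$ and $n_1$, so the two cases agree. Periodicity follows from \eqref{in}.

Write
$$I_+-I_0=\sum_kc_ke^{ik\varphi},\qquad \varphi_+-\varphi=\sum_kd_ke^{ik\varphi}.$$
For $k\ge1$ compute $c_k$ on the line $\Im\varphi=-Y$, where $|X|=e^{-10\pi}$. By \eqref{stokes} the result is \eqref{ck}. This completes the proof of Theorem \ref{T2}. We also have $c_{-k}=\bar c_k$ and
\begin{equation}\label{bounds}
|c_k|\le C\e e^{-|k|Y},\qquad |d_k|\le Ce^{-|k|Y}.
\end{equation}

It remains to bound the mean $c_0$. For real solutions put $\psi=\phi-\zeta(I,\tau)/\e$. With $\tau$ as the time, $(I,\psi)$ obeys the equations of the Hamiltonian
$$H_1\big(I,\psi+\zeta(I,\tau)/\e,\tau\big).$$
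For fixed $\e$ its first and second derivatives are $O(\tau^{-2})$, hence integrable. So $(I,\psi)$ and its derivative in $\varphi$ converge as $\tau\to\pm\infty$. The limits are $(I_\pm,\varphi_\pm+\beta(I_\pm,\pm\infty))$.

The integral $\oint I\,d\psi$ over $0\le\varphi\le2\pi$ does not depend on $\tau$. Therefore $\oint I_+\,d\varphi_+=2\pi I_0$, that is, $\oint(I_+-I_0)\,d\varphi_+=0$. By \eqref{bounds},
$$c_0=\sum_{k\ne0}ik\,c_kd_{-k}=O(\e e^{-2\gamma/\e}).$$
The harmonics with $|k|\ge2$ are also $O(\e e^{-2\gamma/\e})$ in total. Thus \eqref{ck} with $k=1$ gives \eqref{main}, and Theorem \ref{T1} is proved. \qed

\subsection{Further generalisations}
Suppose that (A) holds with finitely many points $\zeta_1,\zeta_2,\dots$ on the line $\Im s=\gamma$, numbered from left to right, each a simple crossing. Then \eqref{main} holds with the sum of their contributions.

To see this, apply \eqref{match} and Lemma \ref{L4} at each point in turn. By \eqref{jump}, the earlier passages replace $X_j$, up to a factor $1+O(\e L^4)$, by
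$$\tilde X_j=X_j\prod_{k<j}(1+\tilde X_k)^{i(\zeta_j'-\zeta_k')\Theta_k/2\pi}.$$
If $Y$ is lowered by a large constant, all the $\tilde X_j$ stay small. They are holomorphic functions of $e^{i\varphi}$ with linear terms $X_j$. So $\sum\Theta_j\log(1+\tilde X_j)$ has the same first Fourier coefficient as $\sum\Theta_jX_j$, and the rest of \S\ref{sec:end} is unchanged.

We do not treat degenerate crossings, singularities of $H$ itself which are nearer than the first crossing, or systems with several slow degrees of freedom.

\section{Proof of Theorem \ref{T3}}

Restriction of the formal invariant to $\phi=0$ gives a series $\hat P=\sum\e^nP_n$ with $P_0=I$ and $\hat P\circ\R=\hat P$. Suppose that the conclusion fails. After shrinking $U$,
\begin{equation}\label{small}
\big(\sup\nolimits_U|P_n|/n!\big)^{1/n}\to0 .
\end{equation}

Follow the given path until it is near the crossing. Continue it in the curve $I=I_0$ to the half annulus \eqref{half}, with the determination of $\ell$ obtained by continuation. Let $\mathcal N$ be a thin simply connected neighbourhood of the path and the half annulus, spread over $(I,\tau)$ space. It will be shrunk finitely many times. On $\mathcal N$ the map $\R$ is holomorphic in $\e$, with first order term $V_0=T\partial_\tau$.

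\medskip\noindent
{\em Step 1: the $P_n$ continue to $\mathcal N$, and $|P_n|\le C^{n+1}n!$ there.}
We use interpolating vector fields, as in \cite{GV}. The formal vector field $\hat V=\e^{-1}\log(1+\Delta)$ annihilates $\hat P$, and conversely every formal first integral of $\hat V$ is invariant under $\R$.

Let $f$ be one of the coordinates $I,\tau$. The iterates $\R,\dots,\R^k$ are defined for complex $|\e|\le c/k$. There $\Delta^kf$ is bounded by $C2^k$, and it vanishes to order $k$ at $\e=0$. By the Schwarz lemma,
$$|\Delta^kf|\le C(2k|\e|/c)^k .$$
Let $V^{[n]}$ be the vector field with components
$$\e^{-1}\sum_{k=1}^{n+1}\frac{(-1)^{k-1}}{k}\,\Delta^kf .$$
It agrees with $\hat V$ through order $\e^n$. For $|\e|\le c_1/n$ it equals $V_0+O(\e)$, uniformly in $n$.

For large $n$ its integral curves are therefore graphs over $\tau$, close to the curves $I={\rm const}$. Let $\pi_n(I,\tau,\e)$ be the value of $I$ at $\tau_0$ on the integral curve through $(I,\tau)$. By \eqref{small}, the function
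$$\sum_{j\le n}\e^jP_j(\pi_n,\tau_0)$$
is holomorphic and bounded on $\mathcal N\times\{|\e|\le c_1/n\}$, uniformly in $n$. It is a first integral of $V^{[n]}$ with the same values as $\hat P$ at $\tau_0$, through order $\e^n$. So its Taylor coefficients of orders $j\le n$ continue the $P_j$. Cauchy's estimate finishes the step.

\medskip\noindent
{\em Step 2: an invariant with very small error.}
On a smaller neighbourhood, the three balls inequality bounds $P_n/n!$ by a weighted geometric mean of its bounds on $U$ and on $\mathcal N$. Thus \eqref{small} holds on $\OO$ as well. For every $\Lambda>0$ we get
$$|P_n|\le C_\Lambda(n/\Lambda)^n\qquad\text{on }\OO .$$

Given $\e>0$, let $\tilde P$ be the sum of the terms of $\hat P$ of order at most $n=\lfloor\Lambda/4\e\rfloor$. Keep $n$ fixed and let the parameter vary in the disc of radius $2\e$. In this disc $\Delta\tilde P$ is bounded by $4C_\Lambda$, and it vanishes to order $n+1$ at the centre. The Schwarz lemma gives
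\begin{equation}\label{super}
|\Delta\tilde P|\le4C_\Lambda2^{-n-1}\le4C_\Lambda e^{-\Lambda/6\e}.
\end{equation}
Also $\tilde P=P_0+\e P_1+O(\e^2)$, and \eqref{M} applies to $P_0+\e P_1$. Hence
$$\tilde P=K/2\pi+\e f_1(K)+O(\e^2)\qquad\text{on }\OO .$$

\medskip\noindent
{\em Step 3: the contradiction.}
Start an orbit $w_n$ at $K=2\pi I_0$, $Z=Z_0$, with $Z_0$ in the rectangle
$$|\Re Z_0+2r|\le r/2,\qquad -r\le\Im Z_0\le-4\e .$$
Let $M=\lfloor4r/\e\rfloor$. By Lemma \ref{L4}, the holomorphic function $W(Z_0)=\tilde P(w_M)-\tilde P(w_0)$ satisfies
$$W=\frac{\e\Theta}{2\pi}\log\big(1+e^{-2\pi iZ_0/\e}\big)+O(\e^2L^4).$$
Only the remainder depends on $\Lambda$. For small $\e$ we therefore have $|W|\le C\e$ in the rectangle, and $|W|\ge c\e$ at the point $-2r-5i\e$. Here $c$ and $C$ are independent of $\Lambda$.

On the lower side of the rectangle the whole orbit lies in $\OO$. There \eqref{super} gives $|W|\le4MC_\Lambda e^{-\Lambda/6\e}$. The harmonic measure of this side, seen from $-2r-5i\e$, is at least $c'\e$. By the two constants theorem,
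$$\frac cC\le\Big(\frac{4MC_\Lambda}{C\e}\,e^{-\Lambda/6\e}\Big)^{c'\e}.$$
As $\e\to0$ the right side tends to $e^{-c'\Lambda/6}$. This is impossible for large $\Lambda$. \qed

\section{Discussion of the singularities for the pendulum}

We locate the crossings of \eqref{pend} and prove Corollary \ref{C}. Here $H=p^2/2-g\cos q$. On $\CC\setminus[1,\infty)$ let
$$\mathbf K(m)=\int_0^{\pi/2}\frac{d\theta}{\sqrt{1-m\sin^2\theta}},\qquad \mathbf B(m)=\frac12\int_0^m\mathbf K(m')\,dm',$$
so that $\mathbf B(1)=1$. The libration of energy $E=g(2m-1)$ has
\begin{equation}\label{ell}
I=\frac{8\sqrt g}{\pi}\,\mathbf B(m),\qquad \omega=\frac{\pi\sqrt g}{2\mathbf K(m)},\qquad p=2\sqrt{gm}\ {\rm cn}\Big(\frac{2\mathbf K\phi}{\pi}\Big),
\end{equation}
and $q=\omega^{-1}\int_0^\phi p\,d\phi'$. The condition $I=I_0$ reads $\mathbf B(m)=\mu$, where $\mu=\sqrt{g_*/g}$.

\begin{Lemma}\label{L6}
The cycles $I=I_0$ continue holomorphically in $g$ to the set $\Re g\ge g_*$, $g\ne g_*$. If $\Im g>0$ there, then $\Im\omega>0$. As $g\to g_*$ in this set, $m\to1$ with $|\arg(1-m)|<\pi$.
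\end{Lemma}

\begin{proof}
From the integral we see that $\Re\mathbf K>0$, including on both sides of the cut, and that $\Im\mathbf K$ has the sign of $\Im m$. So $\mathbf B$ is injective on the upper half plane. It is continuous up to the boundary. It is also proper, since $|\mathbf B|\sim\frac12|m|^{1/2}\log|m|$ at infinity.

The function $\mathbf B$ maps $(-\infty,1]$ onto itself, and maps the upper side of the cut into $\Re\mu>1$. The connected set $\{\Im\mu>0,\ \Re\mu\le1\}$ thus avoids the image of the boundary. It contains image points near $0$, so it lies entirely in the image. By reflection, $\mathbf B$ has a holomorphic inverse $m(\mu)$ near $\{\Re\mu\le1\}\setminus\{1\}$. This inverse preserves the sign of the imaginary part, and tends to $1$ as $\mu\to1$.

If $\Re g\ge g_*$ and $g\ne g_*$, then $0<|\mu|<1$. So $m$ is defined and $m\ne0,1$. The period lattice of the Jacobi functions does not degenerate, so the poles of ${\rm cn}$ stay off the line $\mathbf K\RR$. Hence \eqref{ell} is holomorphic near real $\phi$.

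Finally, if $\Im g>0$, then $\arg\mu\in(-\pi/4,0)$ and $\arg\mathbf K\in(-\pi/2,0)$. Therefore $\omega=\pi\sqrt{g_*}/(2\mu\mathbf K)$ has positive imaginary part.
\end{proof}

A libration approaches the two saddles $q=\pm\pi$ at once. We therefore pass to the quotient of $\CC^2\setminus\{0\}$ by $z\mapsto-z$. The cycles avoid $0$, since $m\ne0$. In the quotient the action-angle variables are $(I/2,2\phi)$ and the frequency is $2\omega$. The separatrix becomes a single loop, with
$$\lambda=\sqrt g,\qquad S=8\sqrt g ,$$
and we take $\Sigma=\{q=0\}$.

For real $g\downarrow g_*$ the cycles are ordinary librations which follow this loop. By Lemma \ref{L6} and analytic continuation, they are the orbits of Definition \ref{D1} whenever $g\to g_*$ in $\Re g\ge g_*$. Indeed $E-E_*=-2g(1-m)$ has bounded argument. So a point $\tau_*$ reached in this way, with $g(\tau_*)=g_*$ and $g'(\tau_*)\ne0$, is a simple crossing, and
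\begin{equation}\label{Thp}
\Theta=-4g'(\tau_*)/g_* .
\end{equation}
Since $p$ is even and $q$ is odd in $\phi$, the function $\partial_IH_1$ is odd. Hence $\beta=0$.

\medskip\noindent
{\em Proof of Corollary \ref{C}(a).}
In the strip $|\Im\tau|\le\eta$ we have $|\cosh\tau|\ge\cos\eta$, so $|g-1|\le1-g_*$. Thus $\Re g\ge g_*$, with $g=g_*$ only at $\tau=\pm i\eta$. Lemma \ref{L6} applies everywhere else in the strip.

Let $\Pi=\{\Re\tau>0,\ 0<\Im\tau<\eta\}$. In $\Pi$ and on its upper side we have $\Im g>0$, hence $\Im\omega>0$. As $\Pi$ is convex, $\zeta(I_0,\cdot)$ is injective on it. This function maps the lower side of $\Pi$ onto $\RR^+$ and the left side onto $[0,i\gamma_0]$. It maps the upper side into $\Im\zeta>\gamma_0$, and it tends to infinity with $\tau$. The image of $\Pi$ therefore contains
$$\{\Re\zeta>0,\ 0<\Im\zeta\le\gamma_0\}.$$
By reflection in the two axes, $\tau$ is a holomorphic function of $\zeta$ on $|\Im\zeta|\le\gamma_0$ with $\pm i\gamma_0$ removed. It tends to $i\eta$ as $\zeta\to i\gamma_0$.

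For $|\Re\tau|\ge1$, both $g-1$ and $g'$ are $O(e^{-2|\Re\tau|})$, whatever the value of $\Im\tau$. The action-angle variables depend on $\tau$ only through $g$. This gives the continuation to sectors at infinity, and the bounds on $\omega$ and $H_1$.

So (A) holds in the quotient, with $\tau_*=i\eta$ and $\zeta_*=2i\gamma_0$. By \eqref{Thp},
$$\Theta=-8i(1-g_*)\tan\eta/g_* .$$
Apply \eqref{main} with the action $I/2$ and the phase $2\varphi$ to obtain the stated formula. \qed

\medskip\noindent
{\em Proof of Corollary \ref{C}(b).}
The map $g:\CC\to\CC$ is a branched covering with finitely many critical values. Join $g(\tau_0)$ to $g_*$ by a path in $\Re g>g_*$ which avoids critical values, except possibly at its starting point. This path lifts to a path from $\tau_0$ to a point $\tau_*$ with $g'(\tau_*)\ne0$. By the discussion above, $\tau_*$ is a simple crossing.

Every formal invariant descends to the quotient. Indeed $H_1$ has period $\pi$ in $\phi$, and $\partial_\phi\mathcal I_n$ is determined by $H_1$ and $\mathcal I_{n-1}$. By induction each $\mathcal I_n$ has period $\pi$. So Theorem \ref{T3} applies. \qed

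\end{document}
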